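\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Velocity selection for needle crystals]
{Velocity selection for needle crystals\\ in the two-phase Stefan problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steadily growing dendrites are studied for the planar two-phase Stefan problem with the Gibbs--Thomson law, at any undercooling below the latent heat. For isotropic surface tension, it is shown that there is no symmetric needle crystal near Ivantsov's parabola. An arbitrarily weak fourfold anisotropy of strength $\alpha$ restores such crystals. Their velocities are of order $\alpha^{7/4}$, and the prefactors are confined to a discrete set. This establishes the selection law of microscopic solvability theory for the two-phase Stefan problem. No numerical input is used.
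\end{abstract}
\maketitle

\section{Introduction}

A crystal growing into an undercooled melt forms dendrites whose tips advance at a reproducible speed. Heat conduction alone does not determine this speed, and explaining it is one of the classical purposes of the Gibbs--Thomson correction.
\smallskip

a) Let a curve $\Gamma(t)$ separate solid from liquid in the $(x,z)$-plane. The temperature $u$ is measured from the melting point, in units of latent heat over heat capacity. We consider
\begin{equation}\label{stefan}
\left\{\begin{aligned}
\partial_tu-\Delta u&=0&&\text{in }\R^2\setminus\Gamma(t),\\
\jump{u}=0,\quad u&=-d_0\,a(\theta)\,\mathcal K&&\text{on }\Gamma(t),\\
-\jump{\partial_\nu u}&=V_\Gamma&&\text{on }\Gamma(t),\\
u&\to-\Theta&&\text{as }z\to+\infty .
\end{aligned}\right.
\end{equation}
The normal $\nu$ points into the liquid and makes the angle $\theta$ with the $z$-axis. Further, $\jump{\cdot}$ is the liquid value minus the solid value, $V_\Gamma$ is the normal velocity, and the curvature $\mathcal K$ is positive for a convex solid. The parameters are the capillary length $d_0>0$, the undercooling $\Theta\in(0,1)$, and the anisotropy $\alpha\in[0,1/2]$ in the surface stiffness
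\[
a(\theta)=1-\alpha\cos4\theta .
\]
For $\alpha=0$ this is the classical Stefan problem with surface tension in the terminology of Pr\"uss, Simonett and Zacher \cite{PSZ}.
\smallskip

b) We look for a solid $\{z<\zeta(x)\}$, with $\zeta$ bounded above, which moves upward at constant speed $V>0$. Define the P\'eclet number $p>0$ by Ivantsov's relation
\[
\Theta=\sqrt{\pi p}\,e^{p}\operatorname{erfc}\sqrt p ,
\]
and measure lengths in units of $2p/V$. In the moving frame the heat operator becomes $\cA=\Delta+2p\partial_z$. With the modified Bessel function $K_0$, the kernel
\[
k(x,z)=\pi^{-1}e^{-pz}K_0(pr),\qquad r=(x^2+z^2)^{1/2},
\]
satisfies $\cA k=-2\delta_0$. The symbol of $\cA$ vanishes only at the origin. Hence we have a Liouville property: entire solutions of $\cA v=0$ with sublinear growth are constant. A bounded temperature field is therefore given by
\[
u(x,z)=-\Theta+p\int_\R k(x-x',z-\zeta(x'))\,dx',
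\]
since this integral grows at most logarithmically. Problem \eqref{stefan} reduces to an integral equation of the type introduced in \cite{NG},
\begin{equation}\label{NG}
\sigma\,\cG(\zeta')'+\frac{\Theta}{p}=W[\zeta],\qquad
W[\zeta](x):=\int_\R k\big(x-x',\zeta(x)-\zeta(x')\big)\,dx'.
\end{equation}
Here $\cG(0)=0$ and
\[
\sigma=\frac{d_0V}{2p^2},\qquad
\cG'(q)=(1+q^2)^{-3/2}\Big(1-\alpha+\frac{8\alpha q^2}{(1+q^2)^2}\Big).
\]
By a \emph{needle crystal} we mean an even solution $\zeta\in C^2(\R)$ of \eqref{NG}, with $\sigma>0$, which is bounded above.

For $\sigma=0$ there is Ivantsov's solution $\zeta_*(x)=-x^2/2$, see \cite{Iv}. Introduce parabolic coordinates
\begin{equation}\label{parab}
x+iz=\xi-i\xi^2/2,\qquad \xi=s+iy .
\end{equation}
Then $u=0$ in the solid, and $u+\Theta=\Theta\operatorname{erfc}(\sqrt p(1+y))/\operatorname{erfc}\sqrt p$ in the liquid $y>0$. This solution exists for every $V$. The question is which velocities survive when $d_0>0$.
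\smallskip

c) We say that even functions $\zeta_n$ \emph{tend to the Ivantsov parabola} if they are uniformly bounded above, $\zeta_n\to\zeta_*$ locally uniformly, and $(\zeta_n'')$ is uniformly bounded on $(0,R)$ for each $R$.

\begin{theorem}\label{main}
There are a closed discrete set $\cZ\subset[0,\infty)$ with $0\notin\cZ$, and an infinite subset $\cZ'\subset\cZ$, such that the following holds for every $\Theta\in(0,1)$.
\begin{itemize}
\item[(a)] \emph{Existence.} Let $\beta\in\cZ'$. For all sufficiently small $\alpha>0$ there is a real analytic needle crystal with
\[
\sigma=2^{9/4}(\alpha/\beta)^{7/4}(1+o(1))\quad\text{as }\alpha\to0,
\]
and $|\zeta-\zeta_*|+|\zeta'-\zeta_*'|\le C\sigma(1+|x|)$. These crystals tend to the Ivantsov parabola as $\alpha\to0$.
\item[(b)] \emph{Selection.} Suppose that needle crystals with parameters $(\sigma_n,\alpha_n)$ tend to the Ivantsov parabola, and that $\alpha_n\to0$. Then $\sigma_n\to0$, and every finite limit point of
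\begin{equation}\label{beta}
\beta_n=2^{9/7}\alpha_n\sigma_n^{-4/7}
\end{equation}
belongs to $\cZ$. In particular, $\sigma_n\le C\alpha_n^{7/4}$ for large $n$.
\end{itemize}
\end{theorem}

Thus the selected velocities are
\[
V=\frac{2^{13/4}p^2}{d_0}\Big(\frac{\alpha}{\beta}\Big)^{7/4}(1+o(1)),
\]
where the numbers $\beta$ do not depend on the undercooling. Taking $\alpha_n=0$ in (b) we obtain the following.

\begin{corollary}\label{iso}
Let $\alpha=0$ and $\Theta\in(0,1)$. For each $M$ there are $R,\delta>0$ such that no needle crystal, for any $\sigma>0$, satisfies
\[
\zeta\le M\ \text{ on }\R,\qquad |\zeta''|\le M,\quad|\zeta-\zeta_*|\le\delta\ \text{ on }[-R,R].
\]
\end{corollary}

d) The rigorous theory of the Stefan problem with surface tension covers weak solutions \cite{Lu}, local strong solutions \cite{EPS,PSZ}, the stability of spheres \cite{Ha,PSZ}, and radial solutions with jumps \cite{NS}. Dendrites are named in \cite{PSZ} as a reason for the model, but they lie outside the scope of these works.

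The statements of Theorem \ref{main} were predicted under the name of \emph{microscopic solvability}, through computations \cite{Me} and asymptotics beyond all orders \cite{BP,BHL}; see the surveys \cite{KKL,BM}. The exponent $7/4$ and the inner equation \eqref{inner} below come from that literature. The effect is invisible at every order of the expansion in $\sigma$.

For a local model, a third order ordinary differential equation, the mechanism was analyzed by Kruskal and Segur \cite{KS}, and nonexistence was proved by Amick and McLeod \cite{AM}. The closest rigorous result is that of Xie \cite{Xie}, which builds on work with Tanveer on viscous fingers \cite{XT}. It concerns a one-sided model, without heat conduction in the solid, in the limit of small P\'eclet number. It gives isotropic nonexistence in a class of analytic functions, and reduces existence to the vanishing of a Stokes constant whose zeros are known numerically.

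Here both phases conduct heat, the P\'eclet number is arbitrary, and the required zeros are proved to exist. To our knowledge, needle crystals have not been constructed before for \eqref{stefan}.
\smallskip

e) In Section 2 we solve \eqref{NG} for every small $\sigma$, allowing a corner at the tip. Section 3 treats the inner equation. Section 4 continues the interface to complex $x$ and shows that the inner equation determines the sign of the corner. Theorem \ref{main} then follows in Section 5.

Relaxing the condition at the tip is a standard device, see \cite{KKL}. Reading off the mismatch on the imaginary axis is the idea of \cite{KS,XT}, and Borel transforms were applied to inner equations in \cite{Co}. The main new steps are the inversion of the linearized problem along the whole parabola, the complex continuation for $p>0$ under a mere curvature bound, and the proof of infinitely many sign changes.
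\smallskip

f) We do not prove that $\cZ'=\cZ$, nor that the crystals are unique or dynamically stable. Shapes far from the parabola, three dimensions, and the general material laws of \cite{PSZ} are not treated. Throughout, $p$ is fixed and $h=\sqrt\sigma$.

\section{Crystals with a Corner}

A \emph{cornered crystal} is an even function $\zeta$, bounded above and of class $C^2$ on $[0,\infty)$, which solves \eqref{NG} for $x>0$. It is a needle crystal precisely when
\[
\mu:=\zeta'(0+)
\]
vanishes. We write $\br x=(1+x^2)^{1/2}$.

\begin{theorem}\label{corner}
For small $\sigma>0$ and $\alpha\in[0,1/2]$ there is a cornered crystal $\zeta=\zeta_*+\eta$ with
\[
|\eta|+|\eta'|\le C\sigma\br x,\qquad |\eta''|\le C\sigma^{0.7}\br x^2\qquad(x>0),
\]
such that $\mu=\mu(\sigma,\alpha)$ is continuous in $\sigma$.
\end{theorem}

In this section $t$ is the arclength on the parabola, $dt=\br x\,dx$, so that $\br x$ is comparable to $(1+|t|)^{1/2}$. We put $\theta=\arctan x$ and $a=a(\theta)$. H\"older norms refer to $t$, and $\|\cdot\|$ is the supremum norm. For even $\eta$ let
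\[
[\eta]_1=\sup_{t>t'\ge0}\frac{|\eta(t)-\eta(t')|}{\min(t-t',\sqrt{t-t'})},\qquad
[\eta]_2=[\eta]_1+\sup_{t>0}|\eta_{tt}|,
\]
and $[\eta]=[\eta]_1+\sigma[\eta]_2$. These seminorms ignore constants, which only translate the crystal. The derivative of $\br xW$ at $\zeta_*$ is
\begin{equation}\label{L0}
L_0\eta=\br x\int_\R k_z\big(x-x',\zeta_*(x)-\zeta_*(x')\big)\big(\eta(x)-\eta(x')\big)\,dx'.
\end{equation}
For Ivantsov's solution, $\partial_zu/p$ has the boundary values $0$ and $-2\br x^{-2}$. The jump relations therefore give
\begin{equation}\label{pv}
{\rm p.v.}\!\int_\R k_z\big(x-x',\zeta_*(x)-\zeta_*(x')\big)\,dx'=-\br x^{-2}.
\end{equation}
Let $\cH$ be convolution with ${\rm p.v.}\,\chi(t)/(\pi t)$, where $\chi\in C_c^\infty(\R)$ is even and equals $1$ on $[-1,1]$.

\begin{lemma}\label{expand}
{\rm(a)} For small $[\eta]_1$ and $t>0$,
\[
\br x\big(W[\zeta_*+\eta]-\Theta/p-\sigma\cG(\zeta_*'+\eta')'\big)=\sigma a\br x^{-2}+L_\sigma\eta+\cN(\eta).
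\]
Here $L_\sigma\eta=L_0\eta-\sigma a\eta_{tt}+\sigma a_1\eta_t$ with $a_1$ bounded, $\cN(0)=0$, and
\[
\|\cN(\eta)-\cN(\tilde\eta)\|\le C([\eta]+[\tilde\eta])[\eta-\tilde\eta].
\]
{\rm(b)} For bounded even Lipschitz functions $\eta$,
\[
|L_0\eta+\eta\cos\theta+\sin\theta\,\cH\eta|_{C^{0.9}}\le C\|\eta\| .
\]
\end{lemma}

\begin{proof}
Write $\pi k=e^{-p(r+z)}\cdot e^{pr}K_0(pr)$, and note that $\partial_z(r+z)=(r+z)/r$. The asymptotics of $K_0$ give
\[
|\partial_z^jk|\le Cr^{-j}(1+r)^{-1/2}\quad(j=1,2),\qquad |\nabla k_z|\le Cr^{-3/2}\quad(r\ge1).
\]
With $d=\big||t|-|t'|\big|$ we also have
\begin{equation}\label{schur}
\int_\R\br x\br{x'}^{-1}(1+d)^{-3/2}\,dt'\le C .
\end{equation}

(a) If $[\eta]_1$ is small, the points of the perturbed curve above $x$ and $x'$ have distance $r\ge cd$. The integrand of the second derivative of $W$ in the directions $\eta_1,\eta_2$ is therefore at most $C[\eta_1]_1[\eta_2]_1(1+d)^{-3/2}$. By \eqref{schur}, this settles the contribution of $W$. For the curvature term we compute
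\[
\br x\,\cG(\zeta')'=\br x^3\cG'(-x+\br x\eta_t)\,\big(\eta_{tt}-\br x^{-2}+x\br x^{-3}\eta_t\big).
\]
The factor in front equals $a$ at $\eta_t=0$. Its derivatives with respect to $\eta_t$ are bounded for $|\eta_t|\le1/2$, uniformly in $x$. This proves (a).

(b) By \eqref{pv}, the term $\eta(x)$ in \eqref{L0} contributes $-\eta\cos\theta$. For $|t-t'|\le1$, the kernel $\br x\br{x'}^{-1}k_z$ equals $\sin\theta/(\pi(t-t'))$ up to a remainder $O(1+|\log|t-t'||)$ with $t$-derivative $O(|t-t'|^{-1})$. For $|t-t'|\ge1$, the kernel and its $t$-derivative are bounded by a multiple of the integrand in \eqref{schur}. Such remainders map $L_\infty$ into $C^{0.9}$.
\end{proof}

We invert $L_0$ by a linearized Baiocchi transformation, that is, by integrating the temperature in $z$.

\begin{lemma}\label{E}
There is a linear operator $E$ on even functions such that $L_0Ef=f$ and $[Ef]_2\le C|f|_{C^{2.1}}$.
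\end{lemma}

\begin{proof}
Let $|f|_{C^{2.1}}=1$.

(i) \emph{The solid.} In $\{z\le\zeta_*\}$, the function $k(x,z-1)$ is annihilated by $\cA$ and is comparable to $\br z^{-1/2}$. Using it as a barrier in an exhaustion, we find an even solution of $\cA v=0$ with boundary values $f/\br x$. By Schauder estimates, its $C^{2.1}$-norm on unit balls is $O(\br z^{-1/2})$. Put
\[
\Phi(x,z)=\int_0^zv(0,z')\,dz'-\int_0^x(x-x')(v_z+2pv)(x',z)\,dx'.
\]
Then $\Phi_z=v$, $\cA\Phi=0$, $|\Phi_x|\le C$ and $|\Phi|\le C\br z^{1/2}$. In the coordinates \eqref{parab} we have $\Phi_s=(1+y)\Phi_x-s\Phi_z$. On $-1/2\le y\le0$, this is bounded in $C^{2.1}$ as a function of $(x,z)$.

(ii) \emph{The liquid.} We have $\cA=|1-i\xi|^{-2}\tilde\cA$, where
\[
\tilde\cA=\partial_s^2+\partial_y^2+2p\big((1+y)\partial_y-s\partial_s\big).
\]
The function $(\br s+p^{-2})e^{-py}$ is a supersolution. So $\Phi$ extends continuously to a solution in $y>0$ with $|\Phi|\le C\br se^{-py}$, and local estimates give $|\Phi_s|\le C\br s^2$.

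Now $(\tilde\cA-2p)\Phi_s=0$, and $s^4+y+C$ is a supersolution of this equation for large $C$. The maximum principle shows that $\Phi_s$ is bounded. By Schauder estimates, it is bounded in $C^{2.1}$ as a function of $(x,z)$.

(iii) \emph{The jump.} Define $\eta=Ef=\frac12\jump{\Phi_y}$. Then $\eta_t=\frac12\jump{\partial_\nu\Phi_s}$, so $\eta_t$ and $\eta_{tt}$ are bounded. On both strips $0<\pm y<1/2$ we have $|\Phi|+|s\Phi_s|+|\Phi_{ss}|\le C\br s$. The equation then gives $|\Phi_y|+|\Phi_{yy}|\le C\br s$.

For $0\le s'<s$, the function $y\mapsto\Phi(s,y)-\Phi(s',y)$ is $O(s-s')$, and its second derivative is $O(\br s)$. By interpolation, its first derivative is bounded by $C(\br s(s-s'))^{1/2}\le C\sqrt{t-t'}$. Hence $[\eta]_2\le C$.

Finally, $\cA\Phi$ is the measure $2\eta\,dx$ on the parabola. The potential
\[
\Psi(x,z)=\int_\R k(x-x',z-\zeta_*(x'))\,\eta(x')\,dx'
\]
is $O((1+r)^{1/2})$, as is $\Phi$. By the Liouville property, $\Phi+\Psi$ is constant. Evaluate \eqref{L0} as a limit from the solid, where Ivantsov's temperature is constant. This gives $L_0\eta=-\br x\Psi_z=\br xv=f$.
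\end{proof}

\begin{lemma}\label{B}
For small $\sigma$ there is a linear operator $\cB$ on bounded continuous even functions, continuous in $\sigma$, such that $L_\sigma\cB f=f$ for $t>0$ and
\[
[\cB f]\le Ch^{-1.8}\|f\|,\qquad[\cB f]_2\le Ch^{-2.6}\|f\|.
\]
\end{lemma}

\begin{proof}
Let $\|f\|=1$. We first solve the complex equation
\begin{equation}\label{ode}
\sigma av_{tt}+e^{i\theta}v=-f\quad(t>0),\qquad v(0)=0.
\end{equation}
Put $\varkappa=e^{i\theta/2}/(h\sqrt a)$ and $v_\pm=v\pm v_t/(i\varkappa)$. Then
\[
\partial_tv_\pm=\pm i\varkappa v_\pm+O(|v_+|+|v_-|)+O(1/h).
\]
Since $\im\varkappa\ge c\min(t,1)/h$, we have $\int_0^\infty\exp(-|\int_t^{t'}\im\varkappa|)\,dt'\le C\sqrt h$. Integrate $v_-$ from infinity, and $v_+$ from $v_+(0)=-v_-(0)$. This defines a contraction with constant $O(\sqrt h)$. Its fixed point satisfies
\[
\|v\|+h\|v_t\|+h^2\|v_{tt}\|\le Ch^{-1/2}.
\]

Extend $v_1=\re v$ evenly and $v_2=\im v$ oddly. The identity $-\sigma a\,\partial_t^2v_2=v_1\sin\theta+v_2\cos\theta$ holds on $\R$, so $\partial_t^2v_2$ is Lipschitz. Put $\eta^1=v_1+\cH v_2$. From $\|\cH\phi\|\le C|\log h|(\|\phi\|+h\|\phi_t\|)$ we obtain
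\[
|\eta^1|+h|\eta^1_t|+h^2|\eta^1_{tt}|\le Ch^{-0.6}\qquad(t>0).
\]
By \eqref{ode}, for $t>0$,
\begin{multline*}
-\sigma a\eta^1_{tt}-\eta^1\cos\theta-\sin\theta\,\cH\eta^1\\
=f-\sin\theta\,(1+\cH^2)v_2+a[\cH,a^{-1}\sin\theta]v_1+a[\cH,a^{-1}\cos\theta]v_2 .
\end{multline*}
The operator $1+\cH^2$ and the two commutators have smooth kernels supported near the diagonal. They map $L_\infty$ into $C^1$. With Lemma \ref{expand}(b) we get
\[
L_0\eta^1-\sigma a\eta^1_{tt}=f+\rho,\qquad|\rho|_{C^{0.9}}\le Ch^{-0.6}.
\]

Let $\rho_h$ be an even mollification of $\rho$ at scale $h$. Then $\|\rho-\rho_h\|\le Ch^{0.3}$ and $[E\rho_h]_2\le Ch^{-1.8}$. Consequently
\[
\|L_\sigma(\eta^1-E\rho_h)-f\|\le Ch^{0.2}.
\]
A Neumann series completes the construction. Each step is continuous in $\sigma$ in the operator norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corner}]
Put $\eta^0=-\sigma E(a\br x^{-2})$ and $\eta=\eta^0+\cB f$. By Lemma \ref{expand}, equation \eqref{NG} becomes
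\[
f=-(L_\sigma-L_0)\eta^0-\cN(\eta^0+\cB f).
\]
On a ball $\|f\|\le C_1\sigma^2$ we have $[\eta]\le C\sigma+CC_1h^{2.2}$. For large $C_1$ and small $h$, the right side maps this ball into itself with Lipschitz constant $O(h^{0.2})$. The fixed point is continuous in $\sigma$, and it gives $[\eta]_1\le C\sigma$ and $[\eta]_2\le Ch^{1.4}$. Subtracting $\eta(0)$ and returning to the variable $x$ yields the assertion.
\end{proof}

\section{The Inner Equation}

The sets in Theorem \ref{main} are determined by
\begin{equation}\label{inner}
\frac{d^2}{d\tau^2}G_\beta(P)=P-\tau,\qquad G_\beta(P)=-2P^{-1/2}+\tfrac25\beta P^{-5/2},
\end{equation}
where $\tau$ is complex. We begin with an estimate that will also be used in Section 4.

\begin{lemma}\label{dich}
For $0<c\le1$ there are $\kappa,C>0$ with the following property. Let $D$ be a set in the $w$-plane. Suppose that from each of its points start two paths $\gamma_\pm$ in $D$, parametrized by arclength and possibly infinite, with $\pm\re\gamma_\pm'\ge c$. Let $U,Z$ be bounded on $D$, and put $X_\pm=U\pm Z$. Let $m>0$ be a function such that, along the paths,
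\[
|d\log m|\le\tfrac c2|dw|,\qquad |U_w-Z|+|Z_w-U|\le\kappa(|U|+|Z|)+m .
\]
Assume that $|X_\pm|\le m$ at the end point of every finite $\gamma_\pm$. Then $|U|+|Z|\le Cm$ on $D$.
\end{lemma}

\begin{proof}
Write $\partial_wX_\pm=\pm X_\pm+e_\pm$. If $b_\pm$ is the end point of $\gamma_\pm$, then
\begin{equation}\label{voc}
X_\pm(w)=e^{\mp(b_\pm-w)}X_\pm(b_\pm)-\int_{\gamma_\pm}e^{\mp(w'-w)}e_\pm(w')\,dw'.
\end{equation}
The first term is absent for an infinite path. For $\delta>0$, the finite number $N=\sup(|U|+|Z|)/(m+\delta)$ therefore satisfies $N\le C(c)(1+\kappa N)$. Choose $\kappa$ small and let $\delta\to0$.
\end{proof}

Consider more generally $\varepsilon^2G(P)_{\tau\tau}=P-\tau$. With $g=G'(\tau)$, introduce
\[
dw=\frac{d\tau}{\varepsilon\sqrt g},\quad \varrho=\frac{\varepsilon\sqrt g}{\tau},\quad
U=\frac{G(P)-G(\tau)}{\tau g},\quad Z=\frac{G(P)_w}{\tau g}.
\]
The equation becomes
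\begin{equation}\label{UZ}
U_w=Z-\varrho-\varrho\Big(1+\frac{\tau g'}{g}\Big)U,\qquad
Z_w=\frac P\tau-1-\varrho\Big(1+\frac{\tau g'}{2g}\Big)Z .
\end{equation}

\begin{lemma}\label{exist}
Let $D$ be a closed convex region on which $\tau(w)$ is holomorphic. Assume that $g$ is holomorphic on the discs $|\tau'-\tau|\le|\tau|/K$, with $|g(\tau')|\le K|g(\tau)|$. Assume that the paths of Lemma \ref{dich} can be taken as rays in two fixed directions, or as segments to two fixed points $b_\pm$. In the second case, prescribe values $X_\pm(b_\pm)$ of modulus at most $K|\varrho(b_\pm)|$.

If $\sup_D|\varrho|$ is small in terms of $c$ and $K$, then \eqref{UZ} has a unique uniformly small holomorphic solution on $D$. It satisfies $|U|+|Z|\le C|\varrho|$, and it inherits continuous or holomorphic dependence on parameters.
\end{lemma}

\begin{proof}
By Cauchy's estimates, $\tau g'/g$ is bounded, $P/\tau-1=U+O(U^2)$, and $\partial_w\log\varrho=O(\varrho)$. Thus $e_\pm$ are holomorphic in $(w,U,Z)$, of size $O(|\varrho|)$ at $U=Z=0$, and have Lipschitz constant $O(|\varrho|+|U|)$. So \eqref{voc} is a contraction on a small ball of bounded holomorphic functions. The bound follows from Lemma \ref{dich}.
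\end{proof}

For $G(P)=-P^{-m}/m$ and $\varepsilon=1$ we have $\varrho=2/((m+3)w)$. Put $Y=1-P/\tau$ and $f=-mU$. Eliminating $Z$ from \eqref{UZ} gives
\begin{equation}\label{power}
mY=f_{ww}-\frac{c_1}{w}f_w+\frac{c_2}{w^2}(1+f),\qquad 1+f=(1-Y)^{-m},
\end{equation}
where $c_1=(3m-1)/(m+3)$ and $c_2=4m(m+1)/(m+3)^2$.

\begin{lemma}\label{borel}
Let $m\ge1/2$ and $\delta>0$. Then \eqref{power} has no holomorphic solution with $f,Y=O(1/|w|)$ in a region $|\arg w|\le\pi/2+\delta$, $|w|\ge R$.
\end{lemma}

\begin{proof}
Suppose there is one. Cauchy's estimates and \eqref{power} give $Y,f=O(|w|^{-2})$ in a right half-plane. So $f$ and $Y$ are Laplace transforms of continuous functions $\hat f,\hat Y$ on $[0,\infty)$ which vanish at $0$. We have $f=mY+\sum_{j\ge2}d_jY^j$ with all $d_j>0$. Hence
\begin{align*}
m\hat Y&=\xi^2\hat f+c_2\xi+c_1\,1*(\xi\hat f)+c_2\,\xi*\hat f,\\
(1-\xi^2)\hat f&=c_2\xi+c_1\,1*(\xi\hat f)+c_2\,\xi*\hat f+\sum_{j\ge2}d_j\hat Y^{*j}.
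\end{align*}
By uniqueness for this Volterra system, $\hat f$ and $\hat Y$ are real on $[0,1]$. Near zero, $\hat f=c_2\xi+o(\xi)$. Let $\xi_0$ be the smaller of $1$ and the first positive zero of $\hat f$. On $(0,\xi_0)$ both $\hat f$ and $\hat Y$ are positive. At $\xi_0$ the left side of the second equation vanishes, while the right side is positive. This is a contradiction.
\end{proof}

We return to \eqref{inner}, for which $w=\frac47\tau^{7/4}+o(1)$ at infinity. Lemma \ref{exist} applies on the sectors $0\le\arg(w-w_0)\le\pi/2+\delta$, with $0<\delta\le\pi/4$ and $w_0>0$ large. By uniqueness, the solutions for different sectors continue one another. We call this solution $P_+$. It is the only solution for which $U,Z\to0$ at infinity in such a sector.

For real $\tau$ in the sector, $v=\im G_\beta(P_+)$ solves $v''=qv$. Here $1/q>0$ is the mean of $\re G_\beta'$ on the segment from $\bar P_+$ to $P_+$. So $v^2$ is convex and tends to zero. It follows that $v$ either has no zero or vanishes identically. We may therefore define
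\[
S(\beta)=\sgn\im P_+(\tau)=\sgn\im U(\tau)\in\{-1,0,1\}.
\]

\begin{theorem}\label{stokes}
We have $S(0)\ne0$. The set $\cZ=\{\beta\ge0:S(\beta)=0\}$ is closed and discrete, and $S$ is locally constant outside $\cZ$. The set $\cZ'$ of points where $S$ changes sign is infinite.
\end{theorem}

\begin{proof}
If $S(0)=0$, reflection of $P_+$ in the real axis contradicts Lemma \ref{borel} with $m=1/2$. Locally in $\beta$, $S$ is the sign of the real analytic function $\im U(w_1;\beta)$, with $w_1>0$ fixed and large. Together with $S(0)\ne0$, this gives the assertions on $\cZ$.

It remains to show that $S$ takes both signs for arbitrarily large $\beta$. We compare $P_+$ with a second solution which is almost real, and show that their difference winds around zero as $\beta$ grows.

(i) \emph{Geometry.} Divide $P$ and $\tau$ by $\sqrt\beta$. The equation becomes
\[
\varepsilon^2G_1(P)_{\tau\tau}=P-\tau,\qquad\varepsilon=\beta^{-7/8},
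\]
and $U,Z$ are unchanged. Up to a real constant, $w=\varphi/\varepsilon$, where
\[
\varphi(\tau)=\int_1^\tau\frac{s^{7/4}\,ds}{\sqrt{s^2-1}},\qquad\varphi(0)=i\varphi_*,\quad\varphi_*>0 .
\]
In the first quadrant $\arg\varphi'\in[-\pi/2,3\pi/8]$, so $\varphi$ is univalent there. Its image is the polygon bounded by $[0,\infty)$, by $[0,i\varphi_*]$, and by the ray from $i\varphi_*$ with direction $7\pi/8$. The inverse map extends across $(0,i\varphi_*)$ by reflection.

Away from $\varphi=0$, the condition on $g$ in Lemma \ref{exist} holds and $|\varrho|\le C\varepsilon/|\varphi-i\varphi_*|$. In the variable $\tilde w=(\varphi-i\varphi_*)/\varepsilon$, system \eqref{UZ} converges as $\varepsilon\to0$ to the system equivalent to \eqref{power} with $m=5/2$.

From now on $\varepsilon$ ranges over $[\varepsilon_1,2\varepsilon_1]$, and $\varepsilon_1\to0$.

(ii) \emph{A real approximate solution near $\tau=1$.} Start from $P^0=\tau$ and define
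\[
P^{j}=\tau+\varepsilon^2G_1(P^{j-1})_{\tau\tau}\quad\text{on}\quad|\tau-1|\le1/4-jL\varepsilon_1 .
\]
We have $P^1-P^0=O(\varepsilon^2)$. For a large constant $L$, Cauchy's estimate halves the successive differences at each step. After $\lfloor1/(8L\varepsilon_1)\rfloor$ steps we obtain $P^*=\tau+O(\varepsilon^2)$ on $|\tau-1|\le1/8$. It is real for real $\tau$, continuous in $\varepsilon$, and solves the equation up to $O(e^{-c_0/\varepsilon})$ for some $c_0>0$.

(iii) \emph{Two exact solutions.} Fix $b>0$ so small that $|\varphi|\le2b$ implies $|\tau-1|<1/8$. Then fix $\delta>0$ so small that
\[
\varphi_1:=\varphi_*\tan2\delta<\min(b/10,c_0/2).
\]
Let $M$ be large. In the $\varphi$-plane, let $D_+$ be the sector with vertex $\varphi_*\tan\delta+M\varepsilon_1$ and sides in the directions $0$ and $\pi/2+\delta$. Lemma \ref{exist} applies on $D_+$, and by uniqueness it yields $P_+$.

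Let $D_0$ be the convex hull of the five points
\[
i(\varphi_*-M\varepsilon_1),\qquad b_\pm=\pm b+ib,\qquad\varphi_1/2,\qquad b/2 .
\]
Lemma \ref{exist} gives a solution $P_0$ on $D_0$ with the same values $X_\pm(b_\pm)$ as $P^*$. Apply Lemma \ref{dich} to the difference of $P_0$ and $P^*$, in the variables $(U,Z)$, on $D_0\cap\{\im\varphi\le b\}$. It gives
\begin{equation}\label{almostreal}
\im U_0(\varphi_1)=O(e^{-c_0/\varepsilon}).
\end{equation}

(iv) \emph{The two solutions differ.} In the variable $\tilde w$, both pairs $(U,Z)$ are $O(1/|\tilde w|)$. By compactness and the uniqueness in Lemma \ref{exist}, they converge as $\varepsilon_1\to0$. The first limit is defined on a half-plane containing the directions $(-\pi/2+\delta,\pi/2+\delta)$. The second is defined on a sector about the direction $-\pi/2$, of half-opening greater than $2\delta$.

If the limits agreed on the overlap, they would contradict Lemma \ref{borel} with $m=5/2$. By uniqueness for ordinary differential equations, the limits of $(U,Z)$ differ at every point of the overlap. In particular they differ at $\tilde w_a=M'e^{i(2\delta-\pi/2)}$, where $M'$ is fixed and large.

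(v) \emph{Winding.} Let $X_\pm$ now denote the differences of the corresponding variables for $P_+$ and $P_0$. Follow the segment from $i\varphi_*+\varepsilon\tilde w_a$ to $\varphi_1$, and then the real axis up to $b/2$. This path lies in $D_+\cap D_0$, and on it
\[
|\partial_wX_\pm\mp X_\pm|\le\kappa(|X_+|+|X_-|),\qquad\kappa=O(1/M').
\]
We take $M'$ so large that $\kappa\ll\delta$. Along the path, $\re w$ increases at rate at least $\sin2\delta$. Hence, once $|X_+|\ge|X_-|/2$, this inequality persists and $d\log|X_+|\ge\frac12\,d\re w$. Before that, $d\log|X_-|\ge-2\,d\re w$.

Suppose that $|X_+|\ge|X_-|/2$ somewhere on the first segment. By (iv), we would have
\[
|X_+(b/2)|\ge c\exp\Big(-\frac{2\varphi_1}{\varepsilon}+\frac{b/2-\varphi_1}{2\varepsilon}\Big)\to\infty,
\]
which is impossible. So $|X_+|<|X_-|/2$ on the first segment, and $\partial_w\log X_-=-1+O(\kappa)$ there. By (iv), $X_-$ has a nonzero limit at the initial point. At $\varphi_1$ we obtain
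\[
|X_-|\ge ce^{-2\varphi_1/\varepsilon},\qquad\arg X_-=\frac{\varphi_*}{\varepsilon}(1+O(\kappa))+O(1),
\]
for a branch of the argument that is continuous in $\varepsilon$.

For small $\varepsilon_1$, this argument takes both values $\pm\pi/2$ modulo $2\pi$ on $[\varepsilon_1,2\varepsilon_1]$. At such values of $\varepsilon$, the difference $U_+-U_0=(X_++X_-)/2$ satisfies $\pm\im(U_+-U_0)\ge|X_-|/4$. Since $2\varphi_1<c_0$, this dominates \eqref{almostreal}. Thus $S(\beta)=\pm1$.
\end{proof}

\section{The Sign of the Corner}

\begin{theorem}\label{sign}
Let cornered crystals $\zeta_n$ tend to the Ivantsov parabola, with $\alpha_n\to0$ and $\mu_n=O(\sigma_n)$. Then $\sigma_n\to0$. If the numbers \eqref{beta} converge to $\beta\in[0,\infty)\setminus\cZ$, then
\[
\sgn\mu_n=-S(\beta)\quad\text{for large }n.
\]
\end{theorem}

\begin{proof}
We drop the index $n$ and put $\eta=\zeta-\zeta_*$. The bound on $\zeta''$ gives $\eta'\to0$ locally uniformly. Since $\zeta$ is uniformly bounded above, the integrand in \eqref{NG} decays exponentially in $x'$, uniformly in $n$. So $W[\zeta]\to\Theta/p$ locally uniformly. Integrating \eqref{NG} over $(0,1)$ shows that $\sigma\to0$.
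\smallskip

(i) \emph{Analyticity.} We use E.~Hopf's method. Fix a large $n$ and $x_0\ge0$, and consider the small triangle
\[
T=\{x\in\C:\ \re x\ge x_0,\ \re x+|\im x|\le x_0+\rho\}.
\]
Let $\tilde\zeta\in C^1(T)$ be holomorphic inside $T$ and real on the real axis. Assume that it agrees with $\zeta$ at $x_0$ and $x_0+\rho$, and that $\tilde\zeta'$ is close to $\zeta'(x_0+)$. Extend it by $\zeta$ to the rest of $\R$.

For $x\in T$, define $W[\tilde\zeta](x)$ by replacing the interval $[x_0,x_0+\rho]$ with the two segments through $x$. Here $r=\pm(x-x')\sqrt{1+q^2}$, where $q$ is the difference quotient of $\tilde\zeta$, which is nearly real. The result is holomorphic in $x$, bounded, and Lipschitz with respect to $\tilde\zeta\in C^1(T)$.

Now solve $\sigma\cG'(\tilde\zeta')\hat\zeta''=W[\tilde\zeta]-\Theta/p$ with the same two boundary values. For small $\rho$, the map $\tilde\zeta\mapsto\hat\zeta$ is a contraction in $C^1(T)$. It is also a contraction on the real interval, where its fixed point is $\zeta$. So $\zeta$ extends holomorphically to $T$, and is $C^2$ up to the boundary. The radius $\rho$ is locally uniform in $x_0$.
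\smallskip

(ii) \emph{The continued equation.} For complex $(x,z)$ and real $x'$, put
\[
\omega=x+iz,\qquad\omega^*=x-iz,\qquad\omega'=x'+i\zeta(x').
\]
The squared distance in the kernel is $r^2=(\omega-\omega')(\omega^*-\bar\omega')$. It does not vanish if $\omega$ lies in the liquid and $\overline{\omega^*}$ lies in the solid. On this simply connected subset of $\C^2$, define
\[
F(x,z)=\int_\R k(x-x',z-\zeta(x'))\,dx'.
\]
On each of the half-lines $\pm x'>0$, we take $\arg r$ continuous and tending to zero at infinity. Then $F$ is holomorphic, and $F(-\bar x,\bar z)=\overline{F(x,z)}$ because $\zeta$ is even.

As $(x,z)$ approaches a real point of the curve with $x>0$, $\arg r$ tends to $-\pi$ for $0<x'<x$, and to $0$ otherwise. Recall that $K_0(e^{-i\pi}r)=K_0(r)+i\pi I_0(r)$. With the entire function $I(x,z)=e^{-pz}I_0(pr)$, the continuation of \eqref{NG} into the first quadrant is therefore
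\begin{equation}\label{cont}
\sigma\cG(\zeta')'+\frac\Theta p=F(x,\zeta(x))-i\int_0^xI\big(x-x',\zeta(x)-\zeta(x')\big)\,dx'.
\end{equation}
We regard $F$ as given. Then \eqref{cont} is a holomorphic differential equation with a Volterra term. By Picard iteration, its solution continues as long as $\zeta'$ stays bounded and away from $\pm i$, and $(x,\zeta)$ stays in the domain of $F$. Differentiation gives
\begin{equation}\label{diff}
\sigma\cG(\zeta')''=A+B\zeta',\qquad A=F_x-i-i\int_0^xI_x\,dx',\quad B=F_z-i\int_0^xI_z\,dx'.
\end{equation}

Let $F_*,A_*,B_*$ be the corresponding quantities for the parabola. By \eqref{parab}, the point $(x,\zeta_*(x))$ lies in the domain of $F_*$ if $0<\im x<2$. The function $F_*$ extends holomorphically across the real points. Indeed, the change of branch at $x'=0$ contributes locally an entire function, and in the remaining integral the contour can be pushed down.

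Fix $R$. For small $c$ and large $n$, the domain of $F$ contains the wedge
\begin{equation}\label{wedge}
0\le\re x\le R,\quad 0<\im x\le\tfrac32,\quad|z-\zeta_*(x)-\eta(\re x)|\le c\im x .
\end{equation}
We claim that on this wedge
\begin{equation}\label{gradF}
\nabla F-\nabla F_*=o(1)+O(\sigma|\log|x||).
\end{equation}
Away from the real axis, $F\to F_*$ with all derivatives, by dominated convergence. Near the real axis, $|\omega-\omega'|$ and $|\omega^*-\bar\omega'|$ are comparable to $|x-x'|$ for bounded $x'$, and
\begin{equation}\label{cauchy}
\nabla k=-\frac1{2\pi}\Big(\frac{\nabla\omega}{\omega-\omega'}+\frac{\nabla\omega^*}{\omega^*-\bar\omega'}\Big)+O(1+|\log|x-x'||).
\end{equation}
The remainder gives an equicontinuous family of integrals. The leading terms give Cauchy integrals along the curve and its conjugate. Their densities $1/(1\pm i\zeta')$ are uniformly Lipschitz on bounded sets, apart from a jump $O(\mu)$ at the tip. By the Plemelj--Privalov theorem, these integrals are equicontinuous up to the curve, apart from a term $O(|\mu|(1+|\log|x||))$. This proves \eqref{gradF}.

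Since $W[\zeta_*]$ is constant, $A_*+B_*\zeta_*'=0$. On the real axis, $B_*$ is the principal value \eqref{pv} plus the half-residues of \eqref{cauchy}. The latter add up to $i\zeta_*'/(1+\zeta_*'^2)$. Hence
\begin{equation}\label{Bstar}
B_*=-\frac{1+ix}{1+x^2}=-\frac1{1-ix}
\end{equation}
for every $p$. As long as the graph of $\zeta$ stays in the wedge, we conclude that
\begin{equation}\label{AB}
A+B\zeta'=-\frac{\eta'}{1-ix}+O(\sup|\eta|)+o(1)+O(\sigma|\log|x||).
\end{equation}
The supremum is taken over the path of integration in \eqref{cont}.
\smallskip

(iii) \emph{Estimates away from $x=i$.} Define
\[
\psi(x)=\int_0^x(1+ix')^{3/4}(1-ix')^{1/4}\,dx',\qquad\psi(i)=i\psi_* .
\]
In the first quadrant $\arg\psi'\in[-\pi/8,3\pi/4]$, so $\psi$ is univalent. The positive real axis is mapped onto a strictly convex graph $\gamma$, whose slope increases from $0$ to $1$. The imaginary axis is mapped onto $[0,i\psi_*]$, followed by a ray with direction $5\pi/4$. Thus the closed image contains the whole region above $\gamma$ with $\re\psi\ge0$.

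Let $T(\psi_0)$ be the part of this region in the cone with vertex $\psi_0$ spanned by $-i$ and $2+i$. It is compact and convex. The preimage of the upper edge of $T(i\psi_*)$ leaves $x=i$ downward. It cannot return to $\im x=1$, because $\arg\psi'\in(\pi/4,3\pi/8)$ on that line. Hence $\im x\le1$ on $T(i\psi_*)$, and $\im x<3/2$ on $T(\psi_0)$ for $\psi_0$ near $i\psi_*$.

Fix such a $\psi_0$, with $\re\psi_0>0$ or $\psi_0\in[0,i\psi_*)$. Then $T(\psi_0)$ avoids $i\psi_*$. Put
\[
w=-i\psi/h,\qquad U=\cG(\zeta')-\cG(\zeta_*'),\qquad Z=\cG(\zeta')_w .
\]
We continue $\zeta$ through the increasing convex sets
\[
T_\ell=T(\psi_0)\cap\{\im\psi-\tfrac12\re\psi\le\ell\},
\]
as long as $N(\ell)=\sup_{T_\ell}(|U|+|Z|)$ stays below a small constant. Each point of $T_\ell$ is joined to $\gamma$, within $T_\ell$, by segments in the directions $2+i$ and $-i$. These serve as the paths $\gamma_+$ and $\gamma_-$.

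The vertical segment has length $O(\im x)$, so the graph of $\zeta$ stays in the wedge \eqref{wedge}. Integration along this segment also gives $|\eta|\le o(1)+C\int^\ell N$. On $\gamma$ we have $U,Z\to0$. By \eqref{diff} and \eqref{AB},
\[
|U_w-Z|+|Z_w-U|\le C(|U|+\alpha+h)(|U|+|Z|)+o(1)+C\int^\ell N+C\sigma|\log|x|| .
\]
The last term contributes only $O(\sigma|\log h|)$ to the integrals \eqref{voc}. So Lemma \ref{dich} yields $N(\ell)\le o(1)+C\int^\ell N$, and Gronwall's inequality gives $N=o(1)$. By (i) and (ii), the continuation reaches all of $T(\psi_0)$, and there
\begin{equation}\label{outer}
|\eta|+|\eta'|+h|\eta''|\to0\quad\text{uniformly}.
\end{equation}
The continuations for different $\psi_0$ agree, since each is obtained along vertical segments.

Put $s=1+ix$. Near $s=0$ we have $\psi-i\psi_*\sim-ics^{7/4}$ with $c>0$. So for each small $\delta>0$, \eqref{outer} holds on
\[
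O_\delta=[\delta/2,1]\cup\{\delta/2\le|s|\le2\delta,\ 0\le\arg s\le9\pi/16\}.
\]
Let $\lambda=(\sigma/\sqrt2)^{2/7}$, so that $\beta_n=2\alpha/\lambda^2$. We now let $\delta=\delta_n\to0$ so slowly that three quantities are at most $\delta^3$: the number $\lambda$, the left side of \eqref{outer} on $O_\delta$, and the $C^2$-norm of $F-F_*$ near $(i,\zeta_*(i))$.
\smallskip

(iv) \emph{The imaginary axis.} Put
\[
\hat P=1-i\zeta',\qquad\hat G(\hat P)=-i\,\cG(\zeta'),\qquad Q=1+iA/B .
\]
For the parabola, $\hat P=Q=s$. Equation \eqref{diff} reads
\begin{equation}\label{Phat}
\sigma\hat G(\hat P)_{ss}=-B(\hat P-Q),
\end{equation}
where
\[
\hat G'(P)=\big(P(2-P)\big)^{-3/2}\Big(1-\alpha-\frac{8\alpha(1-P)^2}{P^2(2-P)^2}\Big).
\]
On $x=iy$ define $Y(y)=\im\zeta(iy)$ and $J=-\sigma\im\hat G(\hat P)$. Then
\[
Y(0)=0,\qquad Y'(0)=\mu,\qquad Y'=-\im\hat P .
\]
The right side of \eqref{cont} is real at $x=iy$ if $\zeta$ is replaced by $\re\zeta$ on the imaginary axis. Take imaginary parts in \eqref{cont}, and use the mean value formula together with \eqref{gradF} and \eqref{Bstar}. As long as $y\le1+o(1)$ and $\eta'=o(1)$ on $[0,iy]$, we obtain the \emph{homogeneous} system
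\begin{equation}\label{axis}
J=\sigma a_2Y',\qquad J'=a_3Y+\int_0^ya_4(y,y')Y(y')\,dy'.
\end{equation}
Here $a_2$ is the mean of $\re\hat G'$ on the segment joining $\hat P$ to its conjugate, $a_4$ is bounded, and
\[
a_3=(1+y)^{-1}+o(1)+O(\sigma|\log y|).
\]

(v) \emph{Estimates near $x=i$.} For real $s_0\le\delta$, let
\[
\Omega(s_0)=\{|s|\le2\delta,\ 0\le\arg(s-s_0)\le5\pi/9\}.
\]
On this set we use the variables
\begin{gather*}
\tau=\frac{\re Q(s_0)+s-s_0}{\lambda},\qquad w=\tfrac47\tau^{7/4},\\
U=\sqrt{\lambda\tau}\,\big(\hat G(\hat P)-\hat G(Q)\big),\qquad Z=\sqrt{\lambda\tau}\,\hat G(\hat P)_w .
\end{gather*}
Fix a small $\kappa$ and then a large $M$. Start at $s_0=\delta$, where $\Omega(s_0)\subset O_\delta$. Decrease $s_0$ as long as $\re Q(s_0)\ge M\lambda$ and the solution continues to $\Omega(s_0)$ with
\begin{equation}\label{boot}
|\hat P|\le4\delta,\qquad|\hat P/Q-1|+|Z|\le\kappa .
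\end{equation}
We show that \eqref{boot} remains strict.

Under \eqref{boot} we have $\eta'=O(\delta)$ and $\eta=O(\delta^2)$. The first derivatives of $A$ and $B$ involve only $\zeta$ and $\zeta'$. Hence
\[
Q=s+O(\delta^2),\qquad Q_s=1+O(\delta),\qquad B=-\tfrac12+O(\delta).
\]
In particular $s_0\ge-C\delta^2$. The circular boundary of $\Omega(s_0)$ therefore lies in $O_\delta$, and $U,Z=o(1)$ on it.

On the imaginary axis, \eqref{boot} and the choice of $\delta$ give $|J'|\le\sigma|\hat G(\hat P)_s|\le Ch$. For $y\le\sigma^2$ we have $|Y|\le y$, and for larger $y$ we have $a_3\ge1/3$. So \eqref{axis} and Gronwall's inequality give $|Y|\le Ch$. Since $Q(s_0)$ would be real if $\zeta$ were real on the axis, $\im Q(s_0)=O(h)=o(\lambda)$. It follows that
\[
Q=\lambda\tau(1+o(1)),\qquad|\tau|\ge M/2,\qquad0\le\arg\tau\le5\pi/9
\]
on $\Omega(s_0)$.

For $M\lambda/4\le|P|\le4\delta$ we have $\hat G'(P)=(2P)^{-3/2}(1+O(M^{-2})+o(1))$. Moreover $(ds/dw)^2=2\sigma(2\lambda\tau)^{-3/2}$. Thus \eqref{Phat} gives
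\[
|U_w-Z|+|Z_w-U|\le C(\kappa+M^{-1}+o(1))(|U|+|Z|)+C/|w| .
\]
From any point, move in the $s$-plane in the direction $1$ or $e^{5\pi i/9}$ until the circular boundary is reached. On these paths $\arg dw$ lies in $[0,5\pi/12]$ and in $[5\pi/9,35\pi/36]$, respectively. Lemma \ref{dich} yields
\begin{equation}\label{tame}
|U|+|Z|\le C/|w|+o(1).
\end{equation}
For large $M$ this improves \eqref{boot}. So the continuation proceeds until $\re Q(s_0)=M\lambda$.

For this $s_0$, let $P=\hat P/\lambda$. We have $(2\lambda)^{3/2}\hat G'(\lambda P)\to G_\beta'(P)$. By \eqref{Phat} and \eqref{tame}, every subsequence has a further subsequence along which $P$ converges to a solution of \eqref{inner}, locally uniformly on the closed sector $0\le\arg(\tau-M)\le5\pi/9$. By \eqref{tame} and the uniqueness in Section 3, the limit is $P_+$. Fix a large real $\tau_1$, and let $iy_1$ be the corresponding value of $x$. Since $Y'=-\im\hat P$ and $S(\beta)\ne0$,
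\begin{equation}\label{top}
\sgn Y'(y_1)=-S(\beta)\quad\text{for large }n .
\end{equation}

(vi) \emph{Transport of the sign.} On $[0,y_1]$ we have $a_2>0$ and $\ell^2:=\sup\sigma a_2\to0$. If $\mu=0$, then \eqref{axis} gives $Y\equiv0$, contrary to \eqref{top}. By linearity, it remains to show that $\mu>0$ implies $Y'(y_1)>0$.

Let $\mu>0$ and $Y_1(y)=\int_0^yY$. On $[0,\sigma^2]$, system \eqref{axis} gives $Y'=\mu(1+o(1))$ and $J=\sigma\mu(1+o(1))$. So $J>Y_1/4$ there. As long as this inequality holds, $Y$ is positive and $Y'\ge Y_1/(4\ell^2)$. Multiplying by $Y=Y_1'$ and integrating, we find $Y_1\le2\ell Y$. For $y\ge\sigma^2$ it follows that
\[
J'\ge(1/3-C\ell)Y>Y_1'/4 .
\]
Hence $J>Y_1/4$ persists up to $y_1$, and $Y'(y_1)>0$.
\end{proof}

\section{Selection of the Velocity}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cZ$ and $\cZ'$ be the sets of Theorem \ref{stokes}. They are defined by \eqref{inner}, so they do not depend on $\Theta$.

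(a) Let $\beta\in\cZ'$. For small $\delta>0$, the signs $S(\beta\pm\delta)$ are opposite. Put
\[
\sigma_\pm=2^{9/4}\big(\alpha/(\beta\pm\delta)\big)^{7/4}.
\]
As $\alpha\to0$, the cornered crystals of Theorem \ref{corner} with parameters $(\sigma_\pm,\alpha)$ satisfy the hypotheses of Theorem \ref{sign}. So $\mu(\sigma_+,\alpha)$ and $\mu(\sigma_-,\alpha)$ have opposite signs for all small $\alpha$. By continuity, $\mu(\sigma,\alpha)=0$ for some $\sigma$ between them.

The corresponding $\zeta$ is a needle crystal. It obeys the bounds of Theorem \ref{corner}. It is real analytic by step (i) of Section 4, which now applies at every $x_0\in\R$. Letting $\delta$ tend to zero slowly with $\alpha$ gives the asymptotic formula for $\sigma$.

(b) Needle crystals have $\mu_n=0$. Theorem \ref{sign} gives $\sigma_n\to0$. It also excludes any subsequence along which $\beta_n$ converges to a point of $[0,\infty)\setminus\cZ$. Since $\min\cZ>0$, we obtain $\liminf\beta_n>0$, which is the last assertion.
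\end{proof}

\begin{proof}[Proof of Corollary \ref{iso}]
Counterexamples with $R=n$ and $\delta=1/n$ would tend to the Ivantsov parabola, with $\beta_n=0\notin\cZ$. This contradicts Theorem \ref{main}(b).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Lu} S. Luckhaus, Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. \emph{European J. Appl. Math.} 1 (1990), 101--111.
\end{thebibliography}

\end{document}
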